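\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\Delta^{\star}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\tO}{\tilde{O}}

\title{Minimum Degree Spanning Tree:\\ Additive-One Approximation in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\opt$ be the smallest maximum degree of a spanning tree of a graph with $n$ nodes and $m$ edges. Computing $\opt$ is NP-hard, but F\"urer and Raghavachari showed how to find a tree of degree $\opt+1$ in $\tO(mn)$ time. Bhattacharya, Farokhnejad, Saranurak and Wang recently obtained degree $\opt+1$ in $\tO(mn^{2/3})$ time, and degree $\lceil(1+\eps)\opt\rceil+1$ in $\tO(m/\eps^2)$ time.

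We give a deterministic algorithm that finds a spanning tree of degree at most $\opt+1$ in $m^{1+o(1)}$ time. The degree bound is optimal unless $\mathrm{P}=\mathrm{NP}$, and the running time is optimal up to a subpolynomial factor. For each guess of $\opt$, the algorithm performs one depth-first search and one maximum flow computation.

Replacing the flow computation by an auction gives degree $\lceil(1+\eps)\opt\rceil+2$ in $\tO(m/\eps)$ time. Both results extend to Steiner trees and to individual degree bounds.
\end{abstract}

\section{Introduction}

The input to the \emph{minimum degree spanning tree} (MDST) problem is a connected undirected graph $G=(V,E)$ with $n$ nodes and $m$ edges. The task is to find a spanning tree whose maximum degree is as small as possible. We write $\opt$ for this minimum. The case $\opt=2$ is the Hamiltonian path problem, so $\opt+1$ is the best guarantee one can expect in polynomial time. F\"urer and Raghavachari \cite{FR92,FR94} attained it with a local search that takes $\tO(mn)$ time.

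Whether low-degree trees can be found in close to linear time has been asked several times \cite{P16,DP20,S24}. Duan, He and Zhang \cite{DHZ20} reached near-linear time at the price of an additive error logarithmic in $n$. Chekuri, Quanrud and Torres \cite{CQT21} approximated the linear programming relaxation in near-linear time. Bhattacharya, Farokhnejad and Wang \cite{BFW26} were the first to speed up the additive-one guarantee, to $\tO(mn^{3/4})$. The best bounds we know of are those of Bhattacharya, Farokhnejad, Saranurak and Wang \cite{BFSW26}: degree $\lceil(1+\eps)\opt\rceil+1$ in $\tO(m/\eps^2)$ time, and degree $\opt+1$ in $\tO(mn^{2/3})$ time. These leave a choice between a weaker degree bound and a polynomially larger running time.

\paragraph{Our Results.}
We obtain the optimal degree bound and almost-linear time together.

\begin{theorem}\label{thm:main1}
There is a deterministic algorithm that computes a spanning tree of maximum degree at most $\opt+1$ in $m^{1+o(1)}$ time.
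\end{theorem}

Apart from $O(m\log n)$ elementary work, the algorithm consists of $O(\log n)$ maximum flow computations on networks with $O(n)$ nodes and $O(m)$ arcs. The factor $m^{o(1)}$ comes only from the flow algorithm. Other flow algorithms give other bounds.

\begin{corollary}\label{cor:other}
With high probability, a spanning tree of maximum degree at most $\opt+1$ can be computed in $\tO(m+n^{1.5})$ time. Such a tree can also be computed in RNC.
\end{corollary}

The first bound is near-linear when $m\ge n^{1.5}$. For comparison with the second, the parallel algorithm of \cite{FR90} guarantees degree $O(\opt\log n)$.

The same approach gives an elementary near-linear-time algorithm that uses no flow computation.

\begin{theorem}\label{thm:main2}
There is a deterministic algorithm that, given $\eps\in(0,1]$, computes a spanning tree of maximum degree at most $\lceil(1+\eps)\opt\rceil+2$ in $\tO(m/\eps)$ time.
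\end{theorem}

If $\eps\opt>1$, then $\lceil\eps\opt/2\rceil\le\lceil\eps\opt\rceil-1$. In this range, running Theorem~\ref{thm:main2} with $\eps/2$ gives the degree bound $\lceil(1+\eps)\opt\rceil+1$ of \cite{BFSW26} and saves a factor $1/\eps$ in time. If $\eps\opt\le1$, then Theorem~\ref{thm:main2} gives $\opt+3$ where \cite{BFSW26} gives $\opt+2$. Table~\ref{tab:results} lists the bounds.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
 & Maximum Degree & Time & Note\\
\hline\hline
\cite{FR92,FR94} & $\opt+1$ & $\tO(mn)$ & \\ \hline
\cite{DHZ20} & $(1+\eps)\opt+O(\eps^{-2}\log n)$ & $\tO(m/\eps^7)$ & \\ \hline
\cite{CQT21} & $\lceil(1+\eps)\opt\rceil+2$ & $\tO(n^2/\eps^2)$ & randomized\\ \hline
\cite{BFW26} & $\opt+1$ & $\tO(mn^{3/4})$ & \\ \hline
\cite{BFSW26} & $\opt+1$ & $\tO(mn^{2/3})$ & \\ \hline
\cite{BFSW26} & $\lceil(1+\eps)\opt\rceil+1$ & $\tO(m/\eps^2)$ & \\ \hline\hline
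\textbf{Theorem~\ref{thm:main1}} & $\opt+1$ & $m^{1+o(1)}$ & \\ \hline
\textbf{Corollary~\ref{cor:other}} & $\opt+1$ & $\tO(m+n^{1.5})$ & randomized\\ \hline
\textbf{Theorem~\ref{thm:main2}} & $\lceil(1+\eps)\opt\rceil+2$ & $\tO(m/\eps)$ & $+1$ in place of $+2$ if $\eps\opt>1$\\ \hline
\end{tabular}
\caption{Running times for constructing a low-degree spanning tree.}\label{tab:results}
\end{table}

We do not achieve degree $\opt+1$ in $\tO(m)$ time on all graphs. That would follow from a near-linear-time maximum flow algorithm. Some progress on flow problems is also necessary: Appendix~\ref{app:barrier} shows that even degree $\opt+O(1)$ in $\tO(m)$ time would give the same time and error for minimum outdegree orientation, where we know of no such algorithm.

\paragraph{Broader Context.}
The guarantee of F\"urer and Raghavachari also holds for Steiner trees \cite{FR94}, and in that form it is used in connectivity oracles for vertex failures \cite{DP20}. The algorithms of \cite{BFW26,BFSW26} are stated for spanning trees, though their authors expect them to extend \cite{BFSW26b}. We prove both of our theorems directly for Steiner trees with a separate degree bound at each node (Theorem~\ref{thm:general}). We do not treat edge costs, for which Singh and Lau \cite{SL15} obtained an additive-one guarantee in polynomial time by iterative relaxation.

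\paragraph{Our Framework.}
The algorithms of \cite{FR94,BFW26,BFSW26} modify a tree or forest by sequences of edge exchanges, and must keep these exchanges from creating cycles. We instead fix a depth-first search (DFS) tree $T$ with root $r$ at the start, and replace connectivity by a weaker requirement. A \emph{cover} is a set of edges that contains an edge leaving each subtree of $T$ other than $T$ itself. Every edge of $G$ joins a node to one of its ancestors in $T$, and we charge the edge to the ancestor only. Three facts give Theorem~\ref{thm:main1}.
\begin{enumerate}
\item \emph{Some cover charges each node other than $r$ at most $\opt-1$ times.} Root an optimal tree at $r$ and direct its edges towards $r$. Each subtree of $T$ is left by one of these directed edges, which must point to an ancestor in $T$. In the optimal tree, a node other than $r$ has at most $\opt-1$ children.
\item \emph{Finding such a cover is a flow problem.} Each edge forms a cycle with a path of $T$. A cover is therefore a circulation with lower bounds on the edges of $T$, and the charges are node capacities.
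\item \emph{A cover yields a spanning tree at a cost of two edges per node.} We split $T$ into disjoint paths and attach each path by a cover edge at its lower end.
\end{enumerate}
The resulting degree is $(\opt-1)+2$.

The individual tools are classical. Selecting the highest edge that leaves a DFS subtree goes back to Tarjan's lowpoints \cite{T72} and was used for network design by Khuller and Vishkin \cite{KV94}. The paths in the third step resemble Schmidt's chain decomposition \cite{Sch13}. The second step is a variant of the reduction from interval covering to flow \cite{VW62}, and its analysis is an instance of Hoffman's circulation theorem \cite{H60}. Our certificates of infeasibility are those of Win \cite{W89} and of \cite{FR94}. Theorem~\ref{thm:main2} adapts the auction algorithm for matching \cite{DGS86,ALT21}, with a geometric growth argument of the kind used in \cite{K06,FR92,BFSW26}. What is new, to our knowledge, is that MDST reduces to the covering problem with no loss beyond the unavoidable additive one.

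\paragraph{Roadmap.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:framework} states four lemmas and derives the theorems from them. The lemmas are proved in Sections~\ref{sec:blocks}--\ref{sec:auction}. The proof of Theorem~\ref{thm:main1} does not use Section~\ref{sec:auction}.

\section{Notations and Preliminaries}\label{sec:prelim}

The graph $G$ is simple and connected, with $n\ge2$. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$. For a function $g$ on $V$ and a set $S\subseteq V$, we write $g(S):=\sum_{w\in S}g(w)$.

\paragraph{Degree Bounds and Obstructions.}
We are given a nonempty set $Q\subseteq V$ of \textbf{terminals} and an integer bound $b(v)\in[1,n]$ for every node $v$. A \textbf{Steiner tree} is a tree in $G$ that contains $Q$. It is a \textbf{$b$-tree} if each of its nodes $v$ has degree at most $b(v)$. Spanning trees are the case $Q=V$.

A set $S\subseteq V$ is an \textbf{obstruction} if at least $2+\sum_{w\in S}(b(w)-1)$ components of $G-S$ contain a terminal.

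\begin{observation}\label{obs:obstruction}
If there is an obstruction, then there is no $b$-tree.
\end{observation}
\begin{proof}
Let $T^\star$ be a $b$-tree and let $S\subseteq V$. Deleting a node of degree $d$ from a forest changes the number of components by $d-1$. So $T^\star-S$ has at most $1+\sum_{w\in S}(b(w)-1)$ components. Every component of $G-S$ that contains a terminal contains one of them.
\end{proof}

\paragraph{The DFS Tree.}
Fix a terminal $r$ and a DFS tree $T$ of $G$ rooted at $r$. The words parent, child, ancestor and depth refer to $T$ from now on. We write $p(v)$ for the parent of $v\neq r$, and $T_v$ for the set consisting of $v$ and its descendants.

Every edge of $G$, including every edge of $T$, joins a node $u$ to a proper ancestor $w$ of $u$. We write it as $(u,w)$ and call it a \textbf{link} with \textbf{tail} $u$ and \textbf{head} $w$. The link \textbf{covers} $v$ if $u\in T_v$ and $w\notin T_v$. Thus it covers the nodes on the path of $T$ from $u$ to $w$, except for $w$. The edges of $G$ with exactly one endpoint in $T_v$ are precisely the links that cover $v$.

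\paragraph{Maximum Flow.}
We use the following results as black boxes. The first derandomizes the algorithm of \cite{CKL22}.

\begin{theorem}\label{thm:flow}
In a directed network with $N$ nodes, $M\ge N-1$ arcs and polynomially bounded integer capacities, an integral maximum flow can be computed deterministically in $M^{1+o(1)}$ time \textup{\cite{BCK23}}, and with high probability in $\tO(M+N^{1.5})$ time \textup{\cite{BLL21}}.
\end{theorem}

\section{Our Framework}\label{sec:framework}

Call a node $v\ne r$ \textbf{required} if $T_v$ contains a terminal, and let $R$ be the set of required nodes. For spanning trees, $R=V\setminus\{r\}$. Define the \textbf{capacities}
\[
c(r):=b(r),\qquad c(w):=b(w)-1\quad\text{for } w\neq r .
\]

\begin{definition}
A \textbf{cover} is a set $A$ of links such that every required node is covered by a link of $A$. For a node $w$, we let $\load_A(w)$ be the number of links of $A$ with head $w$.
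\end{definition}

\begin{definition}
For $D\subseteq R$, let $\Gamma(D)$ be the set of heads of all links of $G$ that cover a node of $D$. The set $D$ is an \textbf{antichain} if no node of $D$ is a proper ancestor of another. An antichain $D$ is \textbf{deficient} if $|D|>c(\Gamma(D))$.
\end{definition}

The first two lemmas translate these objects back to the original problem.

\begin{lemma}\label{lem:round}
Given a cover $A$, we can compute in $O(m)$ time a Steiner tree in which every node $v\neq r$ has degree at most $\load_A(v)+2$, and $r$ has degree at most $\load_A(r)$.
\end{lemma}

\begin{lemma}\label{lem:deficient}
If $D$ is a deficient antichain, then $\Gamma(D)$ is an obstruction.
\end{lemma}

The other two lemmas find covers.

\begin{lemma}\label{lem:exact}
Using $O(m)$ time and one integral maximum flow computation, we can find either a cover $A$ with $\load_A(w)\le c(w)$ for all $w$, or a deficient antichain $D$ together with $\Gamma(D)$. The network has $2n+2$ nodes, $O(m)$ arcs and integer capacities at most $n$.
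\end{lemma}

\begin{lemma}\label{lem:approx}
For $\eps\in(0,1]$, there is a deterministic $\tO(m/\eps)$-time algorithm that either returns a cover $A$ with $\load_A(w)\le\lceil(1+\eps)b(w)\rceil$ for all $w$, or fails. It fails only if a deficient antichain exists.
\end{lemma}

Together they give the general form of our results.

\begin{theorem}\label{thm:general}
Given $G$, $Q$ and $b$, each of the following can be done deterministically.
\begin{enumerate}
\item[(a)] In $O(m)$ time plus one maximum flow computation, and hence in $m^{1+o(1)}$ time, find either a Steiner tree in which every node $v$ has degree at most $b(v)+1$, or an obstruction.
\item[(b)] For $\eps\in(0,1]$, in $\tO(m/\eps)$ time, either find a Steiner tree in which every node $v$ has degree at most $\lceil(1+\eps)b(v)\rceil+2$, or correctly report that there is no $b$-tree.
\end{enumerate}
\end{theorem}
\begin{proof}
Compute $T$ and $R$ in $O(m)$ time. For (a), run Lemma~\ref{lem:exact}. If it returns a deficient antichain, Lemma~\ref{lem:deficient} gives an obstruction. If it returns a cover, Lemma~\ref{lem:round} gives a Steiner tree with degree at most $c(v)+2=b(v)+1$ at every $v\ne r$, and at most $b(r)$ at $r$.

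For (b), run Lemma~\ref{lem:approx} and apply Lemma~\ref{lem:round} to the resulting cover. If the run fails, then there is no $b$-tree by Lemma~\ref{lem:deficient} and Observation~\ref{obs:obstruction}.
\end{proof}

\noindent\textbf{Proof of Theorems~\ref{thm:main1} and~\ref{thm:main2}.}
Let $Q=V$. Say that an integer $d\in[1,n]$ \emph{succeeds} if part (a) of Theorem~\ref{thm:general} returns a tree when $b(v)=d$ for all $v$. Regard $d=0$ as unsuccessful. By Observation~\ref{obs:obstruction}, every unsuccessful $d$ is smaller than $\opt$. In particular, $d=n$ succeeds.

Run a binary search that keeps an unsuccessful lower end and a successful upper end. After $O(\log n)$ calls it finds $d$ such that $d$ succeeds and $d-1$ does not. Then $d\le\opt$, so the tree returned for $d$ has maximum degree at most $\opt+1$. Theorem~\ref{thm:flow} bounds the total time by $m^{1+o(1)}$. The same search with part (b) proves Theorem~\ref{thm:main2}. \qed

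\medskip
The randomized bound in Theorem~\ref{thm:flow} gives the first statement of Corollary~\ref{cor:other}. The second is proved in Appendix~\ref{app:parallel}.

\section{Basic Building Blocks}\label{sec:blocks}

\subsection{From a Cover to a Tree: Proof of Lemma~\ref{lem:round}}

Let $X$ be the set of nodes covered by at least one link of $A$. Then $R\subseteq X\subseteq V\setminus\{r\}$. Order the links of $A$ by increasing depth of their heads, breaking ties by a fixed numbering of the edges. Each node of $X$ selects one edge, as follows.

\begin{framed}
\noindent For each $v\in X$, let $a(v)$ be the first link of $A$, in this order, whose tail lies in $T_v$.
\begin{itemize}
\item If the tail of $a(v)$ is $v$, let $e(v):=a(v)$.
\item Otherwise, let $v'$ be the child of $v$ such that $T_{v'}$ contains the tail of $a(v)$, and let $e(v)$ be the edge of $T$ between $v$ and $v'$.
\end{itemize}
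Let $F$ be the graph on $V$ with edge set $\{e(v):v\in X\}$.
\end{framed}

Some link of $A$ with tail in $T_v$ has its head above $v$, so the first such link does too. Hence $a(v)$ covers $v$. The links $a(v)$ and the edges $e(v)$ are computed in one bottom-up pass over $T$, in $O(m)$ time.

\begin{claim}\label{cl:degree}
We have $\deg_F(x)\le\load_A(x)+2$ for $x\neq r$, and $\deg_F(r)\le\load_A(r)$.
\end{claim}
\begin{proof}
The edge $e(v)$ joins $v$ either to a child of $v$ or to the head of the link $e(v)\in A$. So an edge of $F$ at $x$ is $e(x)$, or $e(p(x))$, or a link of $A$ with head $x$. The first two do not exist when $x=r$.
\end{proof}

\begin{claim}\label{cl:connected}
Every $v\in X$ is connected to $p(v)$ in $F$.
\end{claim}
\begin{proof}
Let $a(v)=(u,w)$, and let $x$ be a node on the path of $T$ from $v$ down to $u$. The link $(u,w)$ covers $x$, so $x\in X$. Since $u\in T_x\subseteq T_v$, we also have $a(x)=(u,w)$. Therefore $e(x)$ is the next edge down this path if $x\ne u$, and $e(u)=(u,w)$. This shows that $v$ is connected to $w$ in $F$.

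Now use induction on the depth of $v$. If $w=p(v)$, we are done. Otherwise, every node on the path of $T$ from $p(v)$ up to $w$, except $w$, is covered by $(u,w)$ and has smaller depth than $v$. By induction, each of these nodes is connected to its parent in $F$. So $p(v)$ is connected to $w$, and hence to $v$.
\end{proof}

Every node other than $r$ on the path of $T$ from a terminal to $r$ is required. By Claim~\ref{cl:connected}, all terminals lie in the component of $F$ that contains $r$. We return a spanning tree of this component, and Claim~\ref{cl:degree} bounds its degrees. \qed

\medskip
When $Q=V$, the graph $F$ is connected and has at most $n-1$ edges, so it is itself the required tree.

\subsection{From an Antichain to an Obstruction: Proof of Lemma~\ref{lem:deficient}}

Let $S:=\Gamma(D)$ and $v\in D$. Every node of $S$ is a proper ancestor of a node of $D$. As $D$ is an antichain, $S$ is disjoint from $T_v$. The set $T_v$ is connected in $G$, and every edge leaving it ends in $S$. So $T_v$ is a component of $G-S$. It contains a terminal and does not contain $r$. Different nodes of $D$ give different components.

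Put $\beta:=\sum_{w\in S}(b(w)-1)$. If $r\in S$, then $c(S)=\beta+1$, so $|D|\ge\beta+2$. If $r\notin S$, then $c(S)=\beta$, so $|D|\ge\beta+1$, and the component of the terminal $r$ is one more. In both cases $S$ is an obstruction. \qed

\section{Finding a Cover by Maximum Flow}\label{sec:flow}

This section proves Lemma~\ref{lem:exact}.

\subsection{Description of the Network}

\begin{framed}
\noindent The nodes are a source $s$, a sink $t$, and two nodes $v$ and $\hat v$ for every $v\in V$. The arcs are:
\begin{enumerate}
\item $v\to p(v)$ with capacity $n$, for every $v\ne r$;
\item $w\to\hat w$ with capacity $c(w)$, for every $w\in V$;
\item $\hat w\to u$ with capacity $n$, for every link $(u,w)$;
\item $s\to p(v)$ and $v\to t$, each with capacity $1$, for every $v\in R$.
\end{enumerate}
\end{framed}

A link $(u,w)$ corresponds to the cycle that goes from $w$ to $\hat w$ to $u$ and then up $T$ to $w$. The arcs of type 4 are the usual encoding of a lower bound of $1$ on the arc $v\to p(v)$. Parallel arcs out of $s$ may be merged.

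Compute an integral maximum flow $f$. Its value is at most $|R|$, and $|R|<n$.

\subsection{Analysis}

\begin{claim}
If $f$ has value $|R|$, then the set $A$ of links $(u,w)$ with $f(\hat w\to u)>0$ is a cover, and $\load_A(w)\le c(w)$ for all $w$.
\end{claim}
\begin{proof}
The load bound follows from integrality and conservation at $\hat w$.

Fix $v\in R$ and let $U:=\{x,\hat x:x\in T_v\}$. All arcs of type 4 are saturated. So $U$ sends one unit to $t$ for each node of $R\cap T_v$, and receives one unit from $s$ for each node of $R\cap T_v$ other than $v$. By conservation, some further arc entering $U$ carries flow. No arc of type 1 or 2 enters $U$. The arc is thus $\hat w\to u$ for a link $(u,w)$ with $u\in T_v$ and $w\notin T_v$. This link is in $A$ and covers $v$.
\end{proof}

Suppose now that the value of $f$ is less than $|R|$. Let $Z$ be the set of nodes reachable from $s$ in the residual network, and put
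\[
D:=\{v\in R:\ v\notin Z\text{ and }p(v)\in Z\}.
\]

\begin{claim}
The set $D$ is a deficient antichain.
\end{claim}
\begin{proof}
The arcs leaving $Z$ form a minimum cut, so their total capacity is less than $|R|$. In particular, no arc of type 1 or 3 leaves $Z$. Hence $Z$ contains all ancestors of each node of $Z\cap V$, and so $T_v\cap Z=\emptyset$ for $v\in D$. Since the parent of each node of $D$ is in $Z$, the set $D$ is an antichain.

For $v\in R\setminus D$, we have $v\in Z$ or $p(v)\notin Z$. So at least one of the two arcs of type 4 belonging to $v$ leaves $Z$.

Next, let $w\in\Gamma(D)$ be the head of a link $(u,w)$ that covers $v\in D$. The node $w$ is $p(v)$ or an ancestor of $p(v)$, so $w\in Z$. Also $u\in T_v$, so $u\notin Z$, and therefore $\hat w\notin Z$. Thus the arc $w\to\hat w$ leaves $Z$.

Adding up these capacities gives $(|R|-|D|)+c(\Gamma(D))<|R|$, as required.
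\end{proof}

The network, the sets $A$, $Z$ and $D$, and the set $\Gamma(D)$ can all be computed in $O(m)$ time. For the last, mark the disjoint sets $T_v$ with $v\in D$ and scan the edges that leave them. This proves Lemma~\ref{lem:exact}. \qed

\section{Finding a Cover in Near-Linear Time}\label{sec:auction}

This section proves Lemma~\ref{lem:approx}. Put
\[
k(w):=\lceil(1+\eps)b(w)\rceil,\qquad H:=\lceil\log_{1+\eps}n\rceil+1=O(\eps^{-1}\log n).
\]

\subsection{Description of the Algorithm}

Each node $w$ keeps a first-in-first-out queue of links with head $w$, and a counter $N(w)$ of the insertions made into this queue. The \textbf{level} of $w$ is $\ell(w):=\lfloor N(w)/k(w)\rfloor$. Levels never decrease. The set $A$ is the union of the queues. Initially, all queues are empty and all counters are $0$.

\begin{framed}
\noindent While some $v\in R$ is not covered by $A$:
\begin{enumerate}
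\item Among the links of $G$ that cover $v$, choose a link $(u,w)$ with $\ell(w)$ minimum.
\item Append it to the queue of $w$, record $v$ as its \textbf{witness}, and increase $N(w)$ by one.
\item If the queue of $w$ now holds more than $k(w)$ links, discard the oldest.
\item If $\ell(w)=H$, stop and fail.
\end{enumerate}
Return $A$.
\end{framed}

Step 1 is always possible, since the link $(v,p(v))$ covers $v$. The chosen link is not already in $A$, because $v$ was uncovered. If the algorithm returns $A$, then $A$ is a cover with $\load_A(w)\le k(w)$ for all $w$. It remains to show that a failure implies a deficient antichain, and to bound the time.

\subsection{Analysis}

We first extend the inequality that defines a non-deficient antichain to arbitrary sets of required nodes. Passing from $c$ to $b$ here accounts for the extra unit of degree in Theorem~\ref{thm:main2}.

\begin{claim}\label{cl:hall}
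Suppose that there is no deficient antichain. If $D\subseteq R$ and $\Gamma(D)\subseteq S\subseteq V$, then $|D|\le b(S)$.
\end{claim}
\begin{proof}
Let $D_0$ consist of the nodes of $D$ with no proper descendant in $D$. This is an antichain, so $|D_0|\le c(\Gamma(D_0))\le c(S)$.

For $v\in D\setminus D_0$, choose a proper descendant $v'\in D$ of $v$ of minimum depth, and put $\varphi(v):=p(v')$. The link $(v',p(v'))$ covers $v'$, so $\varphi(v)\in S$. Also $\varphi(v)\in T_v$, so $\varphi(v)\ne r$. By the choice of $v'$, the node $v$ is the first node of $D$ on the path of $T$ from $\varphi(v)$ to $r$. Hence $\varphi$ is injective, and
\[
|D|\le c(S)+|S\setminus\{r\}|=b(S).\qedhere
\]
\end{proof}

Consider the state just after Step 3 of any iteration, and let $S_i:=\{w:\ell(w)\ge i\}$.

\begin{claim}\label{cl:witness}
The links of $A$ have distinct witnesses. In particular, $|A|<n$.
\end{claim}
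\begin{proof}
A link covers its witness for as long as it stays in $A$, and a node becomes the witness of a new link only when it is uncovered.
\end{proof}

\begin{claim}\label{cl:growth}
If there is no deficient antichain, then $k(S_{i+1})\le k(S_i)/(1+\eps)$ for all $i\ge0$.
\end{claim}
\begin{proof}
Let $w\in S_{i+1}$, so that $N(w)\ge(i+1)k(w)$. The queue of $w$ holds the last $k(w)$ links inserted into it. Just before each of these insertions, the counter of $w$ was at least $i\,k(w)$, so its level was at least $i$. By Step 1, every link covering the corresponding witness then had a head of level at least $i$. This is still true, as levels never decrease.

Let $D$ be the set of witnesses of the links of $A$ with head in $S_{i+1}$. We have shown that $\Gamma(D)\subseteq S_i$. By Claims~\ref{cl:witness} and~\ref{cl:hall},
\[
k(S_{i+1})=|D|\le b(S_i)\le k(S_i)/(1+\eps).\qedhere
\]
\end{proof}

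The queues of the nodes in $S_1$ are full, so $k(S_1)\le|A|<n$. If there is no deficient antichain, then Claim~\ref{cl:growth} gives $k(S_H)<n(1+\eps)^{1-H}\le1$. Thus $S_H$ is empty, and the algorithm does not fail.

\subsection{Running Time Analysis}

The following bounds hold whether or not the algorithm fails.

\medskip\noindent\textbf{Number of Iterations.}
A node $w$ of level $0$ has discarded nothing, so $N(w)=\load_A(w)$. Any other node has $N(w)\le Hk(w)=H\load_A(w)$. The number of iterations is therefore $\sum_wN(w)\le H|A|<Hn$.

\medskip\noindent\textbf{Finding an Uncovered Node.}
For every node, we maintain the number of links of $A$ that cover it, plus one if the node is not required. We need a node whose value is $0$. Inserting or discarding a link adds $\pm1$ along a path of $T$. With a heavy path decomposition of $T$ \cite{ST83}, this path splits into $O(\log n)$ intervals of a fixed ordering of $V$. A segment tree with interval addition and global minimum then handles each iteration in $O(\log^2n)$ time.

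\medskip\noindent\textbf{Choosing the Link.}
For each $i<H$, we store the links whose heads have level $i$ in a balanced search tree, sorted by the preorder number of the tail. Each node of the search tree also stores a link below it whose head has minimum depth. A link covers $v$ exactly when its tail lies in the preorder interval $T_v$ and its head has smaller depth than $v$. So in $O(\log n)$ time we can find a link that covers $v$ and has a head of level $i$, or determine that there is none.

Each $v\in R$ keeps a lower bound $\lambda(v)$, initially $0$, on the levels of the heads of the links that cover it. In Step 1 we query level $\lambda(v)$, and increase $\lambda(v)$ until a link is found. The lower bound stays valid because levels never decrease. There are at most $nH$ unsuccessful queries in total, and one successful query per iteration. When the level of a node rises, we move the links with that head to the next search tree. Each link moves at most $H$ times.

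\medskip
The total time is $O(nH\log^2n+mH\log n)=\tO(m/\eps)$. This proves Lemma~\ref{lem:approx}. \qed

\appendix

\section{A Parallel Implementation}\label{app:parallel}

We prove the second statement of Corollary~\ref{cor:other}. We use two known results: a DFS tree of an undirected graph can be computed in RNC \cite{AA88}, and so can an integral maximum flow in a directed network whose capacities are given in unary \cite{KUW86}.

Compute $T$. For all $d\in[1,n]$ in parallel, solve the network of Section~\ref{sec:flow} with $Q=V$ and $b(v)=d$ for all $v$. Take the smallest $d$ for which the flow has value $|R|$. As in Section~\ref{sec:framework}, we have $d\le\opt$. Depths and preorder intervals in $T$ can be computed in NC by the Euler tour technique \cite{TV85}. Each link $a(v)$ of Section~\ref{sec:blocks} is then a minimum over an interval, and determines $e(v)$. The edges $e(v)$ form the required spanning tree. \qed

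\section{A Barrier to Near-Linear Time}\label{app:barrier}

For a graph $K$, let $d^\star$ be the smallest maximum outdegree of an orientation of $K$. An orientation with outdegree $\lceil(1+\eps)d^\star\rceil$ can be found in $\tO(m/\eps)$ time \cite{K06}, and an optimal one in $m^{1+o(1)}$ time by maximum flow. We know of no $\tO(m)$-time algorithm with constant additive error on all graphs. The next proposition shows that MDST contains this problem.

\begin{proposition}
Suppose that a spanning tree of degree at most $\opt+\gamma$ can be found in time $\tau(m)$ on graphs with at most $m$ edges. Then a graph $K$ with $m\ge1$ edges and no isolated nodes can be oriented with maximum outdegree at most $\max\{d^\star,2\}+\gamma$ in time $\tau(6m)+O(m)$.
\end{proposition}
\begin{proof}
Let $u_1,\dots,u_q$ be the nodes of $K$, where $q\le2m$. Build a graph $G$ from these nodes, a path $y_1,\dots,y_q$, and a node $x_e$ for each edge $e$ of $K$. Join $y_i$ to $u_i$, and join $x_e$ to both endpoints of $e$. Then $G$ is connected and has at most $6m$ edges.

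Given an optimal orientation of $K$, take all edges at the nodes $y_i$, and attach each $x_e$ to the endpoint that $e$ leaves. This is a spanning tree, so $\opt\le\max\{d^\star,2\}+1$.

Conversely, root any spanning tree of $G$ at $y_1$. The parent of $x_e$ in this tree is an endpoint of $e$, and we orient $e$ away from it. The outdegree of $u_i$ is at most its number of children, which is its degree in the tree minus one. A tree of degree $\opt+\gamma$ thus gives the stated bound.
\end{proof}

\end{document}
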